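# Strong uniformity for Galois images of elliptic curves and the abc conjecture in bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a non-CM elliptic curve over a number field of degree at most $d$. We prove that if the mod $p$ Galois image of $E$ does not contain $SL_2(\mathbb F_p)$ for some large prime $p$, then $j(E)$ violates the abc inequality, discriminant term included, by an exponent depending only on $d$. Consequently, the abc conjecture for algebraic numbers of bounded degree implies that the exceptional primes, the cyclic isogeny degrees and the adelic index of $E$ are bounded in terms of $d$ alone.

## 1 Introduction

Let $E$ be an elliptic curve over a number field $K$. The possible groups $E(K)_{tors}$ have been listed for some individual fields, for instance for $\mathbb Q$ by Mazur and for $\mathbb Q(i)$ and $\mathbb Q(\sqrt{-3})$ by Najman [Na]. By Merel's theorem [Me], their order is bounded in terms of $[K:\mathbb Q]$ alone.

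Rational torsion is a small part of the information in the representation $\rho_E:\mathrm{Gal}(\overline K/K)\to GL_2(\widehat{\mathbb Z})$. If $E$ has no complex multiplication (CM), then $\rho_E$ has open image by Serre [Se2]. The strong uniformity problem asks whether the index of this image is also bounded in terms of $[K:\mathbb Q]$ alone.

Over $\mathbb Q$, the Borel case was settled by Mazur [Ma], and the split Cartan case by Bilu and Parent [BP]. Isogenies over a fixed field were studied by Momose [Mo] and by Larson and Vaintrob [LV]. Banwait and Derickx [BD] ask for a bound on isogenies depending only on the degree, and obtain partial results. For the connection with the Bombieri–Lang conjecture, see [A1].

For an algebraic number $\alpha\ne0,1728$, let $h(\alpha)$ be its absolute logarithmic height. For a number field $K$ containing $\alpha$, put
$$r_K(\alpha)=\frac1{[K:\mathbb Q]}\Big(\log|\Delta_K|+\sum_{\alpha\equiv0,\,1728\text{ or }\infty \bmod \mathfrak q}\log N\mathfrak q\Big),\qquad r(\alpha)=r_{\mathbb Q(\alpha)}(\alpha).$$
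A prime with ramification index $e$ divides the different at least $e-1$ times, so $r(\alpha)\le r_K(\alpha)$. The following is the case of $\mathbb P^1$ minus three points of Vojta's conjecture [Vo].

**Conjecture (abc in degree $d$).** *For every $\varepsilon>0$ there is a constant $C(d,\varepsilon)$ such that $h(\alpha)\le(1+\varepsilon)r(\alpha)+C(d,\varepsilon)$ for all $\alpha\neq 0,1728$ of degree at most $d$.*

Our main result is unconditional.

**Theorem 1.** *For every $d$ there are effective constants $c(d)>0$ and $p_0(d)$ with the following property. Let $E$ be a non-CM elliptic curve over a number field of degree at most $d$. Let $p>p_0(d)$ be a prime such that the image of $\rho_E$ modulo $p$ does not contain $SL_2(\mathbb F_p)$. Then*
$$h(j(E))\ge c(d)\sqrt p\qquad\text{and}\qquad r(j(E))\le(1-c(d))\,h(j(E)).$$

The first inequality is a known isogeny estimate. The second is new, and gives the following.

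**Theorem 2.** *Assume the abc conjecture in degree $d$. Then there is a constant $B(d)$ such that, for every number field $K$ of degree at most $d$ and every non-CM elliptic curve $E/K$:*

*(i) the image of $\rho_E$ modulo $p$ contains $SL_2(\mathbb F_p)$ for all primes $p>B(d)$;*

*(ii) the image of $\rho_E$ has index at most $B(d)$ in $GL_2(\widehat{\mathbb Z})$;*

*(iii) every cyclic $K$-isogeny of $E$ has degree at most $B(d)$.*

For $d=2$, part (iii) says that for large $N$ all quadratic points of $X_0(N)$, and hence all rational points of $X_0^+(N)$, are cusps or CM points.

According to [A2], a proof of an effective form of Vojta's conjecture for points of bounded degree has been announced in a preprint of OpenAI. We have not examined that proof, so we state Theorem 2 conditionally.

The main difficulty is that $K$ varies, so $\log|\Delta_K|$ may be comparable to $h(j(E))$. We show that if $r(j(E))$ is close to $h(j(E))$, then the sum of the conjugates of the corresponding point on a modular curve has small Néron–Tate height. We then show that this height cannot be small.

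## 2 Distinct points are almost obtuse

Let $p\ge11$, and let $X$ be $X_0(p)$ or $X_{ns}(p)$. The latter classifies pairs $(E,\phi)$, where $\phi\in\mathrm{End}(E[p])$ and $\phi^2$ is a fixed non-square scalar. Let $w$ be the Atkin–Lehner involution, respectively $(E,\phi)\mapsto(E,-\phi)$.

The map $j:X\to\mathbb P^1$ has degree $m=p+1$, respectively $m=p(p-1)$. The curve $X$ has $O(\sqrt m)$ cusps and at most four elliptic points. Over $\mathbb Z[1/p]$ it has a smooth model $\mathcal X$, and $j$ is finite and generically étale on each fibre [KM]. We write $h(z)=h(j(z))$, and let $R$ be the reduced divisor $j^{-1}\{0,1728,\infty\}$.

A divisor $D$ is regarded as the vector $D-\frac{\deg D}{m}j^*\infty$ in $\mathrm{Jac}(X)(\overline{\mathbb Q})\otimes\mathbb R$. This space carries the Néron–Tate pairing $\langle\ ,\ \rangle$ and norm $|\ |$. Fibres of $j$ give the zero vector, and so do cusps, by the Manin–Drinfeld theorem.

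For $p\nmid n$, let $C_n$ be the correspondence given by cyclic $n$-isogenies. It has degree $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$, and $T_n=\sum_{k^2\mid n}C_{n/k^2}$. These operators and $w$ commute and are self-adjoint. By Faltings' isogeny lemma, a point $y$ of $C_nz$ or $wC_nz$ satisfies $h(y)\ll h(z)+\log (np)$.

For a place $v$, let $\mu_v$ be the Fubini–Study probability measure on $\mathbb P^1$ if $v\mid\infty$, and the unit mass at the Gauss point otherwise. Let $g_v$ and $G_v$ be the Green functions of mean zero attached to $(\mathbb P^1,\mu_v)$ and $(X,j^*\mu_v/m)$, with value $+\infty$ on the diagonal (see [Zh]). Then
$$G_v(z,j^*b)=g_v(j(z),b).\tag1$$

Put $G=\sum_vG_v$. The sum is over the places of a field of definition $F$, with weights $[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Let $G^0$ be the part of the sum with $v\nmid p\infty$. At these places $G_v\ge0$ is the intersection number on $\mathcal X$. The Faltings–Hriljac formula and (1) give, for $z\ne y$,
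$$\langle z,y\rangle=-G(z,y)+\frac{h(z)+h(y)+O(1)}m.\tag2$$

**Lemma 3.** *For $v\mid p\infty$ we have $G_v\ge-O(\log p)/m$. Hence, for $z\neq y$,*
$$\langle z,y\rangle\le-G^0(z,y)+O\Big(\frac{h(z)+h(y)+\log p}m\Big).\tag3$$

*Proof:* Let $v\mid\infty$ and $\mu=j^*\mu_v$. Normalize $dd^c$ by $dd^c\log|t|=\delta_0$. Let $P_1(z,\cdot)$ solve $(-dd^c+\mu)P_1=\delta_z$, and let $P_k$ be the kernel of the $k$-th power of this resolvent on $L^2(\mu)$. By the maximum principle, $P_k\ge0$.

The trace of $P_1(z,\cdot)$ to $\mathbb P^1$ is the corresponding kernel on $\mathbb P^1$. By positivity, the norm of $P_1(z,\cdot)$ in $L^2(\mu)$ is therefore $O(1)$.

The measure $\mu$ is at most an absolute constant times the hyperbolic measure. So Selberg's bound $\lambda_1\ge3/16$ shows that the resolvent has norm at most some absolute $\beta<1$ on functions of mean zero. Thus $|P_k-1/m|\ll\beta^k$ for $k\ge2$, and
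$$G_v=\sum_{k\ge1}(P_k-1/m),$$
since both sides have the same Laplacian and the same mean. Each of the first $O(\log p)$ terms is at least $-1/m$, and the remaining terms sum to $O(1/m)$.

Now let $v\mid p$. By the analogue of (1) for $X(p)\to X$, it suffices to prove the bound $-O(p^{-3}\log p)$ on $X(p)$. There the measure is supported on the $p+1$ vertices given by the Igusa components.

On the Katz–Mazur model over $\mathbb Z_p[\zeta_p]$, with a fixed auxiliary level, these components pass through each supersingular point with distinct tangents [KM, Ch. 13]. Blowing up such a point gives a component of multiplicity $p+1$. It is joined to every Igusa vertex by a path of length $O(p^{-2}\log p)$ (see also [EP]). Removing the auxiliary level changes lengths by a bounded factor.

There are $\gg p$ supersingular points. So the resistance $\Omega$ between two Igusa vertices is $O(p^{-3}\log p)$. The Green function at two such vertices $\eta,\eta'$ is an average, over Igusa vertices $a,b$, of
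$$\tfrac12\big(\Omega(\eta,a)+\Omega(\eta',b)-\Omega(\eta,\eta')-\Omega(a,b)\big).$$
By the minimum principle in each variable, its minimum is attained at such a pair $\eta,\eta'$. ∎

**Lemma 4.** *For every point $z$ we have $|z|^2\ll h(z)+\log p$. For $z\notin R$,*
$$|z|^2=h(z)-G(z,R)+O\big(\log p+h(z)/m\big),\tag4$$
$$G(z,R)=\tfrac56h(z)+O\big(h(z)/\sqrt m+\sqrt{h(z)\log p}+\log p\big).\tag5$$

*Proof:* Let $z\notin R$ and $a=j(z)$. Let $R'=j^*(0)+j^*(1728)+j^*(\infty)-R$ be the ramification divisor. We claim that
$$G(z,j^*a-z)=G(z,R')+O(\log p).\tag6$$
For $v\nmid p\infty$, both local terms equal the valuation of the derivative of $j$ at $z$ in integral local parameters.

For $v\mid p\infty$, we choose an open disc $U\ni a$, identified with the unit disc by a coordinate $s$, such that:

- every component of $j^{-1}U$ is a unit disc with a coordinate $t$ satisfying $s=t^e$, where $e\in\{1,2,3,p\}$;
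- the Dirichlet Green function $g_U(a,\cdot)$, extended by zero, differs from $g_v(a,\cdot)$ by $O(\log p)$.

For $v\mid\infty$, one of finitely many fixed discs will do, with $|s(a)|\le1/2$. For $v\mid p$ and $|a|_v>1$, take $U=\{|j|_v>1\}$ and let $s$ be the Tate parameter.

For $v\mid p$ and $|a|_v\le 1$, use a Weierstrass family with good reduction and parameter $A$. We take $y^2=x^3+Ax+1$ over the residue disc of $0$, $y^2=x^3+x+A$ over that of $1728$, and $A=j$ elsewhere. By Hensel's lemma, the $p$-torsion is constant on every open $A$-disc of radius $|p|_v^3$. The image of such a disc, centred at $A=0$ if it contains that point, is a suitable $U$ of radius at least $|p|_v^9$.

Let $V$ be the component of $j^{-1}U$ containing $z$, and put $u=G_v(z,\cdot)-g_V(z,\cdot)$. Lemma 3 and the minimum principle on $V$ give $u\ge-O(\log p)/m$ everywhere. (At infinite places the curvature contributes $\frac1m\int g_U(a,\cdot)\,d\mu_v=O(1/m)$.) By (1),
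$$u(j^*b)=g_v(a,b)-g_U(a,b)=O(\log p)$$
for every $b$. So the sum of $|u|$ over any fibre of $j$ is $O(\log p)$, and we may replace $G_v$ by $g_V$ in (6). Both local terms then equal $-(e-1)\log|t(z)|_v+O(\log p)$. This proves (6).

Expanding $\langle z,j^*a\rangle=0$ by (2) gives
$$|z|^2=G(z,j^*a-z)-2h(z)+O(1+h(z)/m).$$
By (1), $G(z,R')=3h(z)-G(z,R)+O(1)$. Together with (6), this proves (4). Lemma 3 then gives $|z|^2\ll h(z)+\log p$ for $z\notin R$.

If $j(z)=0$ or $1728$, choose $y\in C_2z$ with CM of conductor $2$. Then $z=C_2y-y_1-y_2$, where $y_1,y_2$ have conductor $4$. Hence $|z|^2\ll\log p$.

Finally, $\deg R=\frac56m+O(\sqrt m)$. Modulo cusps and fibres of $j$, the divisor $R$ is a bounded combination of the elliptic points, so $|R|^2\ll\log p$. Now (5) follows from (2). ∎

## 3 The radical is controlled by the sum of the conjugates

From now on $E$ and $p$ are as in Theorem 1, and $p$ is large. Implied constants may depend on $d$, and $o(\cdot)$ refers to $p\to\infty$. All estimates are effective.

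The projective images $A_4,S_4,A_5$ cannot occur, since inertia above $p$ contains elements of projective order $\gg p$ [Se2, §1]. So the image modulo $p$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup. Thus $E$ gives a point $x$ of degree $k\le2d$ on one of our two curves $X$. Put $h=h(x)$.

We use the isogeny estimate of Gaudron and Rémond [GR], in the form given by Le Fourn [LF, Theorem 5.2]. For a non-CM curve over a field of bounded degree, it gives $p\ll\max(1,h)^2$ in the Borel case and $p\ll\max(1,h)$ in the Cartan case. In both cases
$$h\gg\sqrt m.\tag7$$
This proves the first inequality of Theorem 1, and shows that $\log p=o(h)$.

Let $x=x_1,\dots,x_k$ be the conjugates of $x$, and put
$$D=x_1+\dots+x_k,\qquad \Gamma=\frac1k\sum_{i\ne l}G^0(x_i,x_l).$$

**Lemma 5.** *We have $r(j(E))\le\Gamma+\frac56h+o(h)$ and $r(j(E))\le h-|D|^2/k+o(h)$.*

*Proof:* Let $K=\mathbb Q(x)$, let $\ell\ne p$ be a prime, and work over the maximal unramified extension of $\mathbb Z_\ell$. The values of a local parameter at the conjugates lying in one residue disc generate an order in the corresponding factor of $\mathcal O_K$. The discriminant of this order is the product of their differences, and it is divisible by the discriminant of that factor. Since $p>k$ is at most tamely ramified, we get
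$$\tfrac1k\log|\Delta_K|\le\Gamma+\log p.$$

If $j(x)\equiv0,1728$ or $\infty$ modulo a prime $\mathfrak q\nmid p$ of $K$, then the section $x$ meets the Cartier divisor $R$ of $\mathcal X$ at $\mathfrak q$. By Lemma 3, therefore,
$$r(j(E))\le r_K(j(E))\le\Gamma+G(x,R)+O(\log p).$$
The first assertion now follows from (5). The second follows because (3) and (4) give $|D|^2/k\le h-G(x,R)-\Gamma+o(h)$. ∎

If $\Gamma\le h/12$, then Theorem 1 follows. So we may assume that $x$ has a conjugate $x'\ne x$ with
$$G^0(x,x')\gg h.\tag8$$
It remains to deduce that $|D|^2\gg h$.

## 4 Close conjugates must be isogenous

**Lemma 6.** *We have $x'\in\gamma x$, where $\gamma=C_n$ or $\gamma=wC_n$ and $n\ll1$.*

*Proof:* Put $M=p$ if $X=X_0(p)$ and $M=p^2$ otherwise, so that $M\asymp m$. The Hecke eigenvalues on the Jacobian of $X/w$ are those of weight $2$ newforms $f=\sum a_nq^n$ of level $M$ with $f|w_M=f$. For $X_{ns}(p)$ this is Chen's isogeny theorem [Ch, dSE].

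Such a form vanishes at $i/\sqrt M$, that is, $\sum a_ne^{-2\pi n/\sqrt M}=0$. When $M=p^2$, we also have $a_n=0$ for $p\mid n$. Hence the effective correspondence
$$\Theta=(1+w)\sum_{n\le M^{2/3},\ p\nmid n}e^{-2\pi n/\sqrt M}\,T_n=\sum_n\theta_n(C_n+wC_n)$$
has operator norm $O(1)$. Its degree is $O(M)$. The coefficient $\theta_n$ is a sum of the numbers $e^{-2\pi nl^2/\sqrt M}$, so
$$\theta_n\ll M^{1/4}/\sqrt n,\qquad\theta_1\gg M^{1/4}.$$

As $E$ has no CM, there is at most one cyclic isogeny, up to sign, between the curves underlying $x'$ and $x$. Also $wx\neq x$. So $x$ occurs in at most one of the divisors $C_nx'$, $wC_nx'$, and then only once. Applying (3) to all other points of $\Theta x'-\theta_1x'$ gives
$$-O(h)\le\langle x,\Theta x'\rangle\le\theta_1\langle x,x'\rangle+\theta_n|x|^2+O(h),$$
where the term $\theta_n|x|^2$ is absent if $x$ does not occur.

By (3) and (8), $-\langle x,x'\rangle\gg h$. So that term is present and $\theta_n\gg\theta_1$, which gives $n\ll1$. The lemma follows because the correspondences are symmetric. ∎

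Put $q=np$ if $X=X_0(p)$, and $q=n$ otherwise.

**Lemma 7.** *We have $\gamma=wC_n$. Let $Z$ be the reduced divisor of non-cuspidal fixed points of $\gamma$. Then $G^0(D,Z)\gg h$, and the points of $Z$ have CM of discriminant $-4q$ or $-q$.*

*Proof:* Note that $\gamma\ne1$, as $x'\ne x$. The closure of $\gamma$ in $\mathcal X\times\mathcal X$ is a Cartier divisor, finite and flat over each factor.

Its restriction to the diagonal is the closure of the fixed point divisor $F$, plus a vertical divisor. A vertical component can occur only above a prime dividing $n$, and only when the underlying isogenies have square degree $n>1$. Its multiplicity is then bounded by the content of the modular polynomial $\Phi_n(j,j)$. Therefore
$$h\ll G^0(x,x')\le G^0(x,\gamma x)=G^0(x,F)+O(1).$$

In suitable local coordinates, the branches of $\gamma$ through the diagonal are nontrivial rotations, or, at cusps, maps $t\mapsto\zeta t^{a/b}$ with $ab=n$. So the multiplicities in $F$ are $O(1)$. By (3), each cusp $c$ satisfies $G^0(x,c)\ll h/m$. Hence the cusps contribute $o(h)$ in total.

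Suppose that $\gamma=C_n$. A non-cuspidal fixed point $z$ has a cyclic endomorphism of degree $n$ preserving the level structure. This endomorphism is not scalar modulo $p$, so there are $O(1)$ such points, all of bounded height. Each satisfies
$$G^0(x,z)\le|x||z|+O(h/m)=o(h),$$
which is a contradiction. Thus $\gamma=wC_n$, and $G^0(D,Z)\ge G^0(x,Z)\gg h$.

On $X_0(p)$, a point $(E',C)$ lies in $Z$ exactly when $E'$ has a cyclic endomorphism $\alpha$ of degree $np$ with $\alpha(C)=0$ and $\alpha(E'[p])=C$. On $X_{ns}(p)$, a point $(E',\phi)$ lies in $Z$ exactly when $E'$ has a cyclic endomorphism $\alpha$ of degree $n$ with $\alpha\phi=-\phi\alpha$.

In both cases the trace of $\alpha$ is divisible by $p$ and has absolute value at most $2\sqrt q<p$. So $\alpha^2=-q$. Since $\alpha$ is cyclic, the discriminant of $\mathrm{End}(E')$ is $-4q$ or $-q$. ∎

## 5 The sum of the conjugates cannot be small

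By Lemma 7, $-\langle D,Z\rangle\gg h$. The Cauchy–Schwarz inequality and (7) would finish the proof if we knew that $|Z|^2\ll\sqrt m$, but the available bound is larger by logarithmic factors. We recover these factors from the isogenies between the points of $Z$.

Let $\lambda(a)=2^{\omega(a)}$ if $a$ is a product of distinct primes that do not divide $2np$ and split in $\mathbb Q(\sqrt{-q})$. Let $\lambda(a)=0$ otherwise. If $\lambda(a)\ne0$, then
$$C_aZ-\lambda(a)Z\ \text{ is effective.}\tag9$$

Indeed, normalize each $\alpha$ to act on tangent spaces by a fixed square root of $-q$. For each of the $\lambda(a)$ square roots $b$ of $-q$ modulo $a$, the group $E'[a]\cap\ker(\alpha-b)$ is cyclic of order $a$ and stable under $\alpha$. Dividing by it maps $Z$ to $Z$. The maps given by $b$ and $-b$ are mutually inverse, which proves (9).

Let $\nu(a)$ be the number of square roots of $-q$ modulo $a$. Put $Y=2\sqrt{nm}$ and
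$$T=\sum_{a\le Y}\frac{\nu(a)}a,\qquad S=\sum_{a\le Y}\frac{\lambda(a)^2}{\psi(a)},\qquad N=\frac{\sqrt m\,T}{\log p}.$$

**Lemma 8.**

*(i) $\sum_{a\le Y}\lambda(a)\ll N$, $\ \deg Z\ll N$, and $\sum_{z\in Z}h(z)\ll N\log p$.*

*(ii) $N^2/m\ll S/\log p$ and $|Z|^2\ll\sqrt m\,S$.*

*Proof:* The function $\nu$ is multiplicative and is $O(1)$ on prime powers. For such non-negative functions, [Te, Theorem III.3.5] gives
$$\sum_{a\le Y}\nu(a)\ll \frac{Y}{\log Y}\,T\ll N.$$
Since $\lambda\le\nu$, the first bound follows.

On $X_0(p)$, the points of $Z$ inject into the reduced forms $(a,2b,c)$ of discriminant $-4q$, primitive or not. These have $a\le Y$, and there are at most $\nu(a)$ of them for each $a$. The corresponding $j$-invariant satisfies $\log^+|j|\ll\sqrt q/a$. The $j$-invariants form a Galois stable set of algebraic integers, so the other two bounds follow.

On $X_{ns}(p)$, the number $q$ is bounded, so $T\gg\log p$ and $N\gg p$. There are $O(1)$ possible $j$-invariants, each with at most $p+1$ choices of $\phi$. This proves (i).

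Write $a=a_1a_2$, where $a_2$ is the product of the primes $\ell\nmid2np$ that divide $a$ exactly once. The sum of $\nu(a_1)/a_1$ over all possible $a_1$ is $O(1)$. Using also $\psi(a)/a=\sum_{l\mid a}1/l$ for squarefree $a$, we obtain
$$T\ll\sum_{a\le Y}\frac{\lambda(a)}a\ll\sum_{a\le Y}\frac{\lambda(a)}{\psi(a)}.$$
Hence $T\ll S$, and $T^2\ll S\log p$ by the Cauchy–Schwarz inequality. The latter is the first bound in (ii).

Since $T\ll\log^2p$, we have $\deg Z\ll m$. So (3), Lemma 4 and (i) give
$$|Z|^2\ll\Big(1+\frac{\deg Z}m\Big)\sum_{z\in Z}(h(z)+\log p)\ll\sqrt m\,T\ll\sqrt m\,S.\qquad∎$$

**Lemma 9.** $|D|^2\gg h$.

*Proof:* Consider the effective correspondence
$$A=\sum_{a\le Y}\frac{\lambda(a)}{\psi(a)}\,C_a,$$
which has degree $O(N)$. By (9), $AZ-SZ$ is effective. The divisors $D$ and $AZ$ are disjoint, because $E$ has no CM. So (3) and Lemma 8 give
$$\langle AD,Z\rangle=\langle D,AZ\rangle\le-S\,G^0(D,Z)+O(N^2h/m).$$
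The error term is $O(Sh/\log p)$. By Lemma 7, therefore,
$$|AD|\,|Z|\gg Sh.\tag{10}$$

To bound $|AD|$, write $A^2=\sum_bc_bC_b$ with $c_b\ge0$. Then $\sum c_b\psi(b)\ll N^2$. For primes $\ell\neq p$ we have $C_\ell^2=C_{\ell^2}+\psi(\ell)$. Hence, for squarefree $a=ul$ and $a'=u'l$ with $l=\gcd(a,a')$,
$$C_aC_{a'}=\sum_{l_1l_2=l}\psi(l_2)\,C_{uu'l_1^2}.$$
Summing over $l_2$ and over the choices of $u,u'$ gives $c_b\le4^{\omega(b)}S/b$.

By the Weil bound, $C_b$ has operator norm at most $3^{\omega(b)}\sqrt b$ for these cube-free $b$. So for every $b$,
$$c_b\langle D,C_bD\rangle\le 12^{\omega(b)}b^{-1/2}S|D|^2\ll S|D|^2.$$
We use this estimate when $C_bD$ and $D$ have a common point. Since $E$ has no CM, that happens for at most $k^2$ values of $b$. For all other $b$, (3) gives $\langle D,C_bD\rangle\le O(\psi(b)h/m)$. Thus
$$|AD|^2\ll S|D|^2+N^2h/m\ll S\big(|D|^2+h/\log p\big).$$

Insert this and $|Z|^2\ll\sqrt m\,S$ into (10). The factor $S$ cancels, and by (7),
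$$h^2\ll\sqrt m\,\big(|D|^2+h/\log p\big)\ll h\,\big(|D|^2+h/\log p\big).$$
For large $p$ this gives $|D|^2\gg h$. ∎

Lemmas 5 and 9 prove Theorem 1.

## 6 Under abc, the Galois image cannot be small

*Proof of Theorem 2:* Apply the conjecture with $\varepsilon=c(d)$. For $E$ and $p$ as in Theorem 1, we get
$$c(d)^2\,h(j(E))\le C(d,c(d)).$$
Since $h(j(E))\ge c(d)\sqrt p$, the prime $p$ is bounded. This proves (i).

Let $\Sigma$ consist of $2,3,5$ and the primes up to this bound, and let $H$ be the image of $\rho_E$. By [Se1, IV, §3.4], part (i) implies that $H$ contains $\prod_{\ell\notin\Sigma}SL_2(\mathbb Z_\ell)$.

For each fixed $\ell$, the $\ell$-adic image of a non-CM curve over a field of degree at most $d$ has index bounded in terms of $\ell$ and $d$. This is the theorem of Cadoret and Tamagawa [CT], applied to an elliptic curve over the $j$-line.

Let $H'\subset H$ be the kernel of reduction modulo $\prod_{\ell\in\Sigma}\ell$. Its image in $\prod_{\ell\in\Sigma}GL_2(\mathbb Z_\ell)$ is the product of its pro-$\ell$ projections, and so has bounded index. Only finitely many such images are possible, and each has commutator subgroup open in $\prod_{\ell\in\Sigma}SL_2(\mathbb Z_\ell)$. Hence $H\cap SL_2(\widehat{\mathbb Z})$ has bounded index in $SL_2(\widehat{\mathbb Z})$. As $\det H$ has index at most $d$, this proves (ii).

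A cyclic isogeny of degree $n$ forces the index to be at least $\psi(n)\ge n$, which proves (iii). ∎

**Remark.** The conjecture is used only for the single value $\varepsilon=c(d)$, and an effective constant $C(d,c(d))$ makes the bound in (i) effective.

Deriving torsion bounds from Szpiro-type inequalities goes back to Frey and to Hindry and Silverman [HS]. Counting the radical on a cover branched over three points, as in Lemma 5, is the idea of Elkies [El]. Inequality (3) is a uniform version of Mumford's gap inequality [Mu]. The multiplicities in (9) appear in the work of Gross and Zagier [GZ], and their use in Lemma 9 is modelled on the amplification method of Duke, Friedlander and Iwaniec.
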